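\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
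\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Counting split reductions]{Counting split reductions of abelian varieties with real multiplication over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an ordinary abelian variety of dimension $g\geq 2$ over a global function field with constant field $\bF_q$, whose endomorphism algebra is a totally real field of degree $g$, also after base change. We prove that the number of places of degree $d$ at which $A$ is not absolutely simple is $O(q^{d(1/2+1/(g+2))}/d)$. Explicit Jacobians of arbitrarily large dimension show that the limiting exponent $1/2$ is optimal. We also bound the number of isogenous reductions of two abelian varieties with large monodromy by $O(q^{3d/4}/d)$. The proof counts points in the abelian tower cut out by the unit roots of Frobenius, whose rank we compute using $p$-adic transcendence theory.
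\end{abstract}

\maketitle

\section{Introduction}

\subsection{The number of nonsimple reductions of a given abelian variety}
Shankar and Tang \cite{ST} proved that an abelian surface with real multiplication over a number field has infinitely many reductions which are not absolutely simple. Maulik, Shankar and Tang \cite{MST} proved analogues over global function fields. The heuristic behind these theorems also predicts how many such places there are. This paper studies that question over function fields.

Let $K$ be a global function field of characteristic $p$ with constant field $\bF_q$. For an abelian variety $A$ over $K$, let $N_A(d)$ be the number of places of degree $d$ at which $A$ has good reduction that is not absolutely simple. We write $\End^0=\End\otimes\bQ$.

\begin{mainthm}\label{main}
Let $A$ be an ordinary abelian variety of dimension $g\geq2$ over $K$. Suppose that $\End^0(A)=\End^0(A_{\overline K})$ is a totally real field of degree $g$. Let $r_0$ be the smallest prime factor of $g$ and put $k=g-g/r_0$. Then
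\[
N_A(d)\ll_A \frac1d\, q^{d\left(\frac12+\frac1{2k+2}\right)}\leq \frac1d\,q^{d\left(\frac12+\frac1{g+2}\right)}.
\]
\end{mainthm}

There is no condition on $p$, on its splitting in the totally real field, or on the bad reduction of $A$. The exponent is $3/4$ for surfaces and tends to $1/2$ with $g$. This limit cannot be lowered.

\begin{mainthm}\label{sharp}
Let $p$ be odd, and let $r\equiv1\pmod 4$ be a prime modulo which $p$ is not a square. Then, for some power $q$ of $p$, there is an abelian variety $A$ of dimension $(r-1)/2$ over $\bF_q(t)$ which satisfies the hypotheses of Theorem \ref{main}, and for which
\[
N_A(d)\geq(1+o(1))\,q^{d/2}/d
\]
as $d\to\infty$ through odd integers.
\end{mainthm}

Each odd $p$ admits infinitely many such $r$. The method also applies to the function field version of the problem of Charles \cite{Ch}, in every dimension.

\begin{mainthm}\label{pairs}
Let $A_1,A_2$ be ordinary abelian varieties over $K$ which are not isogenous over $\overline K$. Suppose that for every $\ell\neq p$, the geometric monodromy group of each $A_i$ is open in $\Sp(V_\ell A_i)$. Then the number of places of degree $d$ at which the reductions of $A_1$ and $A_2$ are geometrically isogenous is $O(q^{3d/4}/d)$.
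\end{mainthm}

For example, $A_1$ and $A_2$ may be any two non-isotrivial elliptic curves which are not geometrically isogenous.

\subsection{A heuristic based on the distribution of Frobenius traces}
Let $F=\End^0(A)$ be as in Theorem \ref{main}, and put $Q=q^d$. The Frobenius trace at a place of degree $d$ is one of about $Q^{g/2}$ integers of $F$. Up to roots of unity, a nonsimple reduction occurs when this trace lies in a proper subfield, which leaves $O(Q^{(g-k)/2})$ values. If the traces behaved randomly, there would be $O(Q^{1-k/2}/d)$ such places. For surfaces this is $Q^{1/2}/d$, as in \cite[\S1.2]{ST}. For $g\geq5$ it predicts finitely many places in all. The examples of Theorem \ref{sharp} escape this prediction because they descend to a subfield of $K$ over which $F$ is not defined.

Our results fall short of the heuristic in three respects. For surfaces we obtain the exponent $3/4$ instead of $1/2$. We give no general lower bound. Finally, the method is specific to characteristic $p$ and says nothing about number fields.

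\subsection{Related results}
The infinitude of exceptional places is studied in \cite{Ch,ST,SSTT} over number fields and in \cite{MST,JSY} over function fields. Upper bounds have usually been derived from $\ell$-adic Galois representations. Over finite fields, Chavdarov \cite{Cha} showed that most fibers of a family with large monodromy are simple, and Kowalski \cite{Kow} made this quantitative with the large sieve. Over number fields, see Achter \cite{Ach} and Zywina \cite{Zyw}. For two elliptic curves over a number field, Cojocaru, Hinz and Wang \cite{CHW} obtain the exponent $6/7$ under the generalized Riemann hypothesis. The advantage of reducing a Chebotarev problem to an abelian extension goes back to Murty, Murty and Saradha \cite{MMS}.

We use the $p$-power torsion instead. Igusa curves were applied to the distribution of Frobenius traces of elliptic curves by Katz \cite{Katz} and by Castryck and Hubrechts \cite{CH}. The ramification of these curves was computed by Igusa \cite{Igu}, and Kramer-Miller \cite{KM} has much more general results on unit-root towers. The bound in \S\ref{ram} is of the same kind, and we give a short direct proof. On the full Hilbert modular variety, the monodromy of the unit roots was determined by Ribet \cite{Rib75}. On other bases, D'Addezio's theorem \cite{DA} describes its Zariski closure. We need the $p$-adic closure, which for a subgroup of a torus could be much smaller. For this we use transcendence theory, in the manner of Serre and Henniart \cite{Hen}.

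\subsection{The strategy of the proof}
In the setting of Theorem \ref{main}, the Galois group acts on the \'etale part of $A[p^\infty]$ through a character $\chi$ with values in $(F\otimes\bQ_p)^\times$. Its $g$ components send a Frobenius element to its $g$ unit roots. At a nonsimple place these roots satisfy at least $k$ independent multiplicative relations, taken from a finite list. Such a place therefore splits completely in one of finitely many abelian $p$-adic towers. Two facts about these towers are needed.
\begin{itemize}
\item The characters of the $n$-th layer have conductor of degree $O(p^n)$, whatever the rank of the tower. This follows from a discriminant computation for the Cartier dual of a Frobenius kernel.
\item Each tower has geometric rank at least $k$. We use $\ell$-adic monodromy to find places with multiplicatively independent unit roots, and then apply a theorem of Waldschmidt to their $p$-adic logarithms.
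\end{itemize}
The Weil bound then leaves $O(Qp^{-nk}+p^nQ^{1/2})$ points over $\bF_Q$. Only the first term depends on $k$, and this is why the exponent tends to $1/2$.

\subsection{Organization of the paper}
In \S\ref{unit} we define $\chi$ and translate nonsimplicity into relations among unit roots. We bound conductors in \S\ref{ram} and determine the image of $\chi$ in \S\ref{mono}. The three theorems are proved in \S\ref{proofs}.

\subsection{Notation and conventions}
Let $C$ be the smooth projective curve over $\bF_q$ with function field $K$, and let $g_C$ be its genus. The residue field of a place $v$ has $q_v=q^{\deg v}$ elements. We fix an embedding $\Qbar\subset\Qbar_p$, and $\log$ denotes the $p$-adic logarithm. Its kernel on units is the group of roots of unity.

Until \S\ref{examples}, $A$ is an ordinary abelian variety of dimension $g$ over $K$ such that
\[
F=\End^0(A)=\End^0(A_{\overline K})
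\]
is a product of totally real fields. This covers both Theorem \ref{main} and the variety $A_1\times A_2$ of Theorem \ref{pairs}, for which $F=\bQ\times\bQ$. Let $\Sigma$ be the set of ring homomorphisms $F\to\Qbar$. Let $U\subset C$ be the dense open set where $A$ has good ordinary reduction. We write $\Pi=\pi_1(U)$ and $\Pi^\geom=\pi_1(U_{\overline\bF_q})$. For a place $v$ in $U$, the arithmetic Frobenius $\Frob_v\in\Pi$ acts on torsion points as the Frobenius endomorphism $\pi_v$ of the reduction $A_v$. Implied constants may depend on $A$ and $K$.

\section{Unit roots and nonsimple reductions}\label{unit}
This section attaches to every place in $U$ a lattice of multiplicative relations, and shows that the lattice is large when the reduction is not simple.

\subsection{The unit-root character}
Fix a polarization of $A$. The Rosati involution is positive, hence trivial on $F$. So for $\ell\neq p$, an embedding $\Qbar\to\Qbar_\ell$ gives a decomposition
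\[
V_\ell A\otimes\Qbar_\ell=\bigoplus_{\sigma\in\Sigma}V_\sigma
\]
which is orthogonal for the Weil pairing. For $f\in F$ and $n\geq0$, the trace of $f\pi_v^n$ on $V_\ell A$ is a rational number independent of $\ell$. It follows that $\dim V_\sigma=2h_\sigma$ is independent of $\ell$, and that the characteristic polynomial of $\pi_v$ on $V_\sigma$ is $\sigma(P_v)$ for some $P_v\in F[X]$ independent of $\ell$. If $F$ is a field of degree $g$, then all $h_\sigma$ equal $1$.

The roots of $\sigma(P_v)$ are permuted by $x\mapsto q_v/x$. Since $A_v$ is ordinary, exactly one member of each pair $\{x,q_v/x\}$ is a unit of $\Qbar_p$. Let $u_\sigma(v)\in\Qbar^\times$ be the product of the $h_\sigma$ unit roots of $\sigma(P_v)$.

Let $T=\varprojlim A[p^n](\overline K)\cong\bZ_p^g$. The group $\Pi$ acts on $T$, and the resulting representation $\rho$ on $T\otimes\bQ_p$ is $F\otimes\bQ_p$-linear. Define
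\[
\chi={\det}_{F\otimes\bQ_p}\,\rho:\Pi\longrightarrow(F\otimes\bQ_p)^\times,\qquad \chi_\sigma=\sigma\circ\chi .
\]
The trace of an endomorphism of $A_v$ is the sum of its traces on the \'etale and multiplicative parts of $A_v[p^\infty]$. The eigenvalues of $\pi_v$ are units on the first part and nonunits on the second. Applying this to all $f\pi_v^n$ shows that the eigenvalues of $\rho(\Frob_v)$ on the $\sigma$-component are the unit roots of $\sigma(P_v)$. Hence
\begin{equation}\label{chifrob}
\chi_\sigma(\Frob_v)=u_\sigma(v).
\end{equation}

\subsection{Relations among the unit roots}
For a place $v$ in $U$, put
\[
R_v=\Big\{m\in\bZ^\Sigma:\ \prod_\sigma u_\sigma(v)^{m_\sigma}\text{ is a root of unity}\Big\}.
\]
The next lemma is the usual argument for the finiteness of Serre's Frobenius tori.

\begin{lemma}\label{finite}
Only finitely many subgroups of $\bZ^\Sigma$ occur as $R_v$.
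\end{lemma}
\begin{proof}
The number $\beta=\prod u_\sigma(v)^{m_\sigma}$ is a unit away from $p$, and all its complex absolute values are equal. By the product formula and Kronecker's theorem, it is a root of unity if and only if $w(\beta)=0$ for every valuation $w$ of $\Qbar$ above $p$. Normalize $w(q_v)=1$. As $A_v$ is ordinary, $w(u_\sigma(v))\in\{0,\dots,h_\sigma\}$. Thus $R_v$ is the orthogonal complement of a subset of the fixed finite set $\prod_\sigma\{0,\dots,h_\sigma\}$.
\end{proof}

\begin{lemma}\label{nonsimple}
Let $A$ and $k$ be as in Theorem \ref{main}, and let $v$ be a place in $U$. If $A_v$ is not absolutely simple, then $\rank R_v\geq k$.
\end{lemma}
\begin{proof}
Suppose that $A_v$ is not simple over the extension of degree $N$ of its field of definition. Write $u_\sigma=u_\sigma(v)$. The roots of $\sigma(P_v)$ are $u_\sigma$ and $q_v/u_\sigma$. So there is $b\in F$ with
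\[
\sigma(b)=u_\sigma^N+(q_v/u_\sigma)^N\quad\text{for all }\sigma\in\Sigma.
\]
Suppose that $b$ generates $F$. Then the $\sigma(b)$ are distinct and conjugate over $\bQ$. The two summands of each $\sigma(b)$ are distinct and are exchanged by complex conjugation. The $2g$ eigenvalues of $\pi_v^N$ are therefore distinct and conjugate. So the characteristic polynomial of $\pi_v^N$ is irreducible, contrary to the choice of $N$.

Hence $\bQ(b)$ is a proper subfield of $F$, and its degree is at most $g/r_0$. If $\sigma$ and $\tau$ agree on $\bQ(b)$, then $u_\sigma^N=u_\tau^N$, since both are the unit root of $X^2-\sigma(b)X+q_v^N$. These relations span a lattice of rank $g-[\bQ(b):\bQ]\geq k$.
\end{proof}

\section{Ramification of the $p$-power torsion}\label{ram}
Put $M_n=A[p^n](\overline K)\cong(\bZ/p^n\bZ)^g$. We bound the conductor of every character which factors through the action of $\Pi$ on $M_n$. The algebra $F$ plays no role here.

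\subsection{The discriminant of the dual of a Frobenius kernel}
Let $\cB\to C$ be the N\'eron model of the dual abelian variety $A^\vee$. Let $\omega$ be its cotangent bundle along the identity section, and put $H=\deg\omega$.

\begin{lemma}\label{disc}
There is a finite locally free $C$-scheme whose generic fiber is the \'etale $K$-scheme attached to the Galois set $M_n$, and whose discriminant divisor has degree $p^{ng}(p^n-1)H$.
\end{lemma}
\begin{proof}
Let $G_n$ be the kernel of the $n$-fold relative Frobenius of $\cB$. Since $\cB$ is smooth, $G_n$ is a finite locally free commutative group scheme over all of $C$. Locally its algebra is $\cO_C[x_1,\dots,x_g]/(x_1^{p^n},\dots,x_g^{p^n})$, where the $x_i$ are coordinates along the identity section.

Filter the vector bundle $\cO_{G_n}$ by the powers of the augmentation ideal. The associated graded bundle is the quotient of $\Sym\omega$ by the ideal generated by the $p^n$-th powers of sections of $\omega$. Each variable has average exponent $(p^n-1)/2$ in the $p^{ng}$ surviving monomials. The splitting principle gives
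\[
\deg\cO_{G_n}=\tfrac12\,p^{ng}(p^n-1)H.
\]

Let $D_n$ be the Cartier dual of $G_n$. Its generic fiber is the kernel of the iterated Verschiebung $A^{(p^n)}\to A$. This kernel is \'etale because $A$ is ordinary, and the relative Frobenius identifies $M_n$ with its set of geometric points. As a vector bundle, $\cO_{D_n}$ is dual to $\cO_{G_n}$. The discriminant of $D_n$ is a nonzero section of $(\det\cO_{D_n})^{\otimes-2}$, which has degree $2\deg\cO_{G_n}$.
\end{proof}

\subsection{From discriminants to character sums}
We write $\ff(\psi)$ for the Artin conductor of a character $\psi$, viewed as a divisor on $C$.

\begin{proposition}\label{cond}
If $\psi:\Pi\to\bC^\times$ factors through the action on $M_n$, then $\deg\ff(\psi)\leq4(p^n-1)H$.
\end{proposition}
\begin{proof}
Fix $x\in C(\overline\bF_q)$. Let $I^s$, for $s>-1$, be the ramification groups at $x$ in the upper numbering. The conductor exponent of a representation $W$ with finite image is
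\[
a_x(W)=\int_{-1}^\infty\operatorname{codim}W^{I^s}\,ds .
\]
Suppose that $\psi$ is nontrivial on $I^s$. Then the fixed points of $I^s$ form a proper subgroup of $M_n$, so at least half of the points of $M_n$ are moved. Hence $I^s$ has at most $\frac34p^{ng}$ orbits, and its invariants in the permutation representation $\bC[M_n]$ have codimension at least $\frac14p^{ng}$. Integrating over $s$ gives
\[
a_x(\bC[M_n])\geq\tfrac14\,p^{ng}\,a_x(\psi).
\]
By the conductor--discriminant formula \cite[Ch.~VI]{Se}, the left side is the order at $x$ of the discriminant of the normalization of $D_n$. This is at most the order of the discriminant of $D_n$. Now sum over $x$ and apply Lemma \ref{disc}.
\end{proof}

\begin{corollary}\label{weil}
Suppose that $\psi$ factors through the action on $M_n$ and is nontrivial on $\Pi^\geom$. Then, for $Q=q^d$,
\[
\sum_{x\in U(\bF_Q)}\psi(\Frob_x)\ll p^nQ^{1/2},
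\]
uniformly in $n$, $d$ and $\psi$.
\end{corollary}
\begin{proof}
By Weil's theorem, the $L$-function of $\psi$ is a polynomial of degree $2g_C-2+\deg\ff(\psi)$ whose inverse roots have absolute value $q^{1/2}$. So the sum has absolute value at most
\[
(2g_C-2+\deg\ff(\psi))\,Q^{1/2}+\#(C\setminus U)(\overline\bF_q).
\]
Apply Proposition \ref{cond}.
\end{proof}

\section{Monodromy of the unit roots}\label{mono}
The aim of this section is Theorem \ref{open}, which says that $\log\chi(\Pi^\geom)$ has full rank.

\subsection{The $\ell$-adic monodromy}
We use the theorem of Zarhin and Mori (see \cite{Zar} and \cite[Ch.~XII]{MB}): for an abelian variety $B$ over a global function field and a prime $\ell\neq p$, the Galois representation $V_\ell B$ is semisimple and its commutant is $\End(B)\otimes\bQ_\ell$.

\begin{defn}
We say that $A$ has \emph{large monodromy} if, for every $\ell\neq p$, the image of $\Pi^\geom$ is open in the group $\Sp_F(V_\ell A)$ of $F$-linear symplectic automorphisms of $V_\ell A$.
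\end{defn}

The following argument is due to Ribet \cite{Rib76} over number fields.

\begin{lemma}\label{large}
The variety $A$ of Theorem \ref{main} and the variety $A_1\times A_2$ of Theorem \ref{pairs} have large monodromy.
\end{lemma}
\begin{proof}
Let $\fg$ be the Lie algebra of the image of $\Pi$, tensored with $\Qbar_\ell$, and let $\fs=[\fg,\fg]$. Apply the theorem of Zarhin and Mori over all finite separable extensions of $K$. It shows that $\fg$ is reductive and that the $V_\sigma$ are pairwise nonisomorphic irreducible $\fg$-modules. A central element of $\fg$ acts on each $V_\sigma$ by a scalar. This scalar is half its symplectic multiplier, so it does not depend on $\sigma$. Hence the $V_\sigma$ are also pairwise nonisomorphic irreducible $\fs$-modules.

Each map $\fs\to\fsp(V_\sigma)$ is surjective. In Theorem \ref{pairs} this is a hypothesis, and in Theorem \ref{main} it holds because $\dim V_\sigma=2$. Every isomorphism between symplectic Lie algebras comes from an isomorphism of their standard representations. So these maps have distinct kernels, and the semisimple algebra $\fs$ equals $\prod_\sigma\fsp(V_\sigma)$. Finally, $\Pi/\Pi^\geom$ is abelian, so the Lie algebra of the geometric image, tensored with $\Qbar_\ell$, contains $\fs$.
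\end{proof}

\subsection{Places with independent unit roots}

\begin{lemma}\label{indep}
Suppose that $A$ has large monodromy. For every number field $L\subset\Qbar$, there is a place $v$ in $U$ such that $\prod_\sigma u_\sigma(v)^{m_\sigma}\notin L$ for all nonzero $m\in\bZ^\Sigma$.
\end{lemma}
\begin{proof}
Enlarge $L$ so that it contains every $\sigma(F)$. Choose distinct primes $\ell_\sigma\neq p$, one for each $\sigma\in\Sigma$, which split completely in $L$. Choose embeddings $\Qbar\to\Qbar_{\ell_\sigma}$. The image of $\Pi^\geom$ in $\prod_\sigma\Sp_F(V_{\ell_\sigma}A)$ is open. Indeed, its intersection with a product of open pro-$\ell_\sigma$ subgroups is the product of its own projections, and these projections are open.

For $\ell=\ell_\sigma$, the decomposition $\bigoplus_\tau V_\tau$ is defined over $\bQ_\ell$. Consider the following conditions on an $F$-linear automorphism of $V_\ell A$.
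\begin{enumerate}
\item For $\tau\neq\sigma$, its characteristic polynomial on $V_\tau$ is separable and splits over $\bQ_\ell$.
\item Its characteristic polynomial on $V_\sigma$ is separable, and is a product of one irreducible quadratic polynomial and linear factors over $\bQ_\ell$.
\end{enumerate}
These conditions are open and invariant under conjugation. Inside $\SL_2(\bQ_\ell)^g\subset\Sp_F(V_\ell A)$, take a nonsplit torus in one factor acting on $V_\sigma$ and split tori in the other factors. General elements of this torus satisfy the conditions, and they can be taken arbitrarily close to the identity. By the Chebotarev density theorem, some $\Frob_v$ satisfies the conditions at all the $\ell_\sigma$ simultaneously.

Fix $\sigma$. The map $x\mapsto q_v/x$ permutes the roots of $\sigma(P_v)$ without fixed points and preserves $\bQ_{\ell_\sigma}^\times$. So the two roots outside $\bQ_{\ell_\sigma}$ are $\alpha$ and $q_v/\alpha$, with $\alpha$ a unit root. Choose $s\in\Gal(\Qbar_{\ell_\sigma}/\bQ_{\ell_\sigma})$ exchanging them. Then $s$ fixes $L$, and
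\[
s(u_\sigma(v))=\frac{q_v}{\alpha^2}\,u_\sigma(v),\qquad s(u_\tau(v))=u_\tau(v)\quad(\tau\neq\sigma).
\]
If $\prod_\tau u_\tau(v)^{m_\tau}$ lies in $L$, it follows that $(q_v/\alpha^2)^{m_\sigma}=1$. As $q_v/\alpha^2$ is not a $p$-adic unit, $m_\sigma=0$. This holds for every $\sigma$.
\end{proof}

\subsection{From multiplicative independence to an open image}
We use the following consequence of the $p$-adic Waldschmidt--Masser theorem \cite{Wal}. An exposition covering the $p$-adic case is given in \cite{Das}.

\begin{theorem}[Waldschmidt]\label{wald}
Consider an $e\times n$ matrix whose entries are $p$-adic logarithms of algebraic numbers. If the entries are linearly independent over $\bQ$, then the matrix has rank at least $en/(e+n)$.
\end{theorem}

\begin{theorem}\label{open}
Suppose that $A$ has large monodromy. Then $\log\chi(\Pi^\geom)$ and $\log\chi(\Pi)$ are $\bZ_p$-lattices of full rank in $F\otimes\bQ_p$.
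\end{theorem}
\begin{proof}
Both groups are compact, hence finitely generated $\bZ_p$-modules. It suffices to show that the first spans $F\otimes\bQ_p$. Put $e=\#\Sigma$ and choose $n>e(e-1)$.

Apply Lemma \ref{indep} repeatedly, each time with $L$ containing the numbers $u_\sigma(v)$ already found. This gives places $v_1,\dots,v_{2n}$ such that the $2ne$ numbers $u_\sigma(v_j)$ are multiplicatively independent. The elements
\[
\gamma_j=\Frob_{v_{2j-1}}^{\deg v_{2j}}\,\Frob_{v_{2j}}^{-\deg v_{2j-1}},\qquad 1\leq j\leq n,
\]
have degree zero, so they lie in $\Pi^\geom$. By \eqref{chifrob}, the numbers $\chi_\sigma(\gamma_j)$ are algebraic and multiplicatively independent. They are $p$-adic units, so their logarithms are linearly independent over $\bQ$. By Theorem \ref{wald}, the matrix $(\log\chi_\sigma(\gamma_j))_{\sigma,j}$ has rank at least $en/(e+n)>e-1$. Its rank is therefore $e$, and the $\log\chi(\gamma_j)$ span $F\otimes\bQ_p$.
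\end{proof}

\section{Proofs of the main theorems}\label{proofs}
We first prove one counting statement, which contains both upper bounds. We then construct the examples.

\subsection{Counting places with many relations}

\begin{theorem}\label{count}
Suppose that $A$ has large monodromy, and let $k\geq1$. The number of places $v$ in $U$ of degree $d$ with $\rank R_v\geq k$ is
\[
O\Big(\frac1d\,q^{d\left(\frac12+\frac1{2k+2}\right)}\Big).
\]
\end{theorem}
\begin{proof}
By Lemma \ref{finite}, we may fix a subgroup $R\subset\bZ^\Sigma$ of rank at least $k$ and bound the number $N_R(d)$ of places of degree $d$ with $R_v=R$. Consider the $\bQ_p$-linear map
\[
\phi:F\otimes\bQ_p\to\Hom(R,\Qbar_p),\qquad \phi(y)(m)=\sum_\sigma m_\sigma\,\sigma(y),
\]
and put $\lambda=\phi\circ\log\chi$. By \eqref{chifrob}, $\lambda(\Frob_v)=0$ whenever $R_v=R$.

The image of $\phi$ spans its target over $\Qbar_p$, so it has dimension at least $k$ over $\bQ_p$. By Theorem \ref{open}, $\Lambda=\lambda(\Pi)$ is a free $\bZ_p$-module of rank at least $k$, and $\Lambda_0=\lambda(\Pi^\geom)$ has finite index in $\Lambda$.

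We claim that there is a constant $c$ such that, for all $n$, the map $\Pi\to\Lambda/p^n\Lambda$ factors through the action on $M_{n+c}$. Let $\cE$ be the $\bZ_p$-module of $F$-linear endomorphisms of $T\otimes\bQ_p$ which preserve $T$. By Theorem \ref{open}, there is $c\geq2$ with $p^c\Tr_{F\otimes\bQ_p}(\cE)\subset\log\chi(\Pi)$. If $\gamma$ acts trivially on $M_{n+c}=T/p^{n+c}T$, then $\log\rho(\gamma)\in p^{n+c}\cE$. Hence
\[
\log\chi(\gamma)=\Tr_{F\otimes\bQ_p}\log\rho(\gamma)\in p^n\log\chi(\Pi),
\]
which proves the claim.

Put $Q=q^d$. A place of degree $d$ gives $d$ points of $U(\bF_Q)$. By orthogonality of the characters $\psi$ of $\Lambda/p^n\Lambda$,
\[
d\,N_R(d)\leq\frac1{\#(\Lambda/p^n\Lambda)}\sum_\psi\ \sum_{x\in U(\bF_Q)}\psi(\lambda(\Frob_x)).
\]
At most $[\Lambda:\Lambda_0]$ characters are trivial on $\Lambda_0$, and for these the inner sum is $O(Q)$. For every other character it is $O(p^nQ^{1/2})$, by the claim and Corollary \ref{weil}. Since $\#(\Lambda/p^n\Lambda)\geq p^{nk}$, we obtain
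\[
d\,N_R(d)\ll Qp^{-nk}+p^nQ^{1/2}
\]
uniformly in $n$. Choose $n$ with $Q^{1/(2k+2)}\leq p^n<pQ^{1/(2k+2)}$. Both terms are then $O(Q^{1/2+1/(2k+2)})$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{pairs}}
In both cases Lemma \ref{large} gives large monodromy, and the finitely many places outside $U$ can be ignored.

\begin{proof}[Proof of Theorem \ref{main}]
The first inequality follows from Lemma \ref{nonsimple} and Theorem \ref{count}. The second holds because $k\geq g/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Take $A=A_1\times A_2$, so that $\Sigma=\{1,2\}$. Suppose that the reductions at $v$ become isogenous over an extension of degree $N$. Their Frobenius endomorphisms over that extension have the same unit roots, so $u_1(v)^N=u_2(v)^N$. Thus $(1,-1)\in R_v$, and Theorem \ref{count} applies with $k=1$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}\label{examples}
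We use the curves with real multiplication found by Tautz, Top and Verberkmoes \cite{TTV}. Define $\Phi\in\bZ[x]$ by $\Phi(z+z^{-1})=z^r+z^{-r}$. Let $J$ be the Jacobian over $\bF_p(t)$ of the curve
\[
Y:\ y^2=\Phi(x)+t,
\]
which has genus $g=(r-1)/2$. Let $F=\bQ(\zeta_r+\zeta_r^{-1})$, and let $\mu$ be the minimal polynomial of $\zeta_r+\zeta_r^{-1}$.

The dihedral group of order $2r$ acts on the curve $y^2=z^r+z^{-r}+t$ over $\overline\bF_p(t)$. It is generated by $\delta:z\mapsto\zeta z$, with $\zeta\in\overline\bF_p^\times$ of order $r$, and by $z\mapsto z^{-1}$. The quotient by the involution is $Y$, and the quotient by the whole group is rational. Hence $\delta+\delta^{-1}$ induces an element of the geometric endomorphism algebra of $J$ which is killed by $\mu$. This gives an action of $F$. The Frobenius of $\overline\bF_p/\bF_p$ acts on this copy of $F$ through the class of $p$ in $\Gal(F/\bQ)=(\bZ/r\bZ)^\times/\{\pm1\}$.

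Modulo $r$, the number $-1$ is a square and $p$ is not. So the class of $p$ has even order $2f$. Put
\[
q_0=p^f,\qquad q=q_0^2,\qquad K=\bF_q(t),\qquad A=J_K .
\]
Then $F\subset\End^0(A)$, and the $q_0$-power Frobenius acts on $F$ by an automorphism $\iota$ of order two.

\begin{lemma}\label{example}
The abelian variety $A$ is ordinary, and $\End^0(A_{\overline K})=F$.
\end{lemma}
\begin{proof}
We have $\Phi(x)-2=(x-2)\mu(x)^2$, and $(x-2)\mu(x)$ is separable modulo $p$. So the fiber of $Y$ at $t=-2$ is a rational curve with $g$ nodes, and $A$ has purely toric reduction there. This implies that $A$ is ordinary. Moreover, the monodromy operator at $t=-2$ is $F$-linear, has square zero and has rank $g$. It is therefore nonzero on each of the planes $V_\sigma$.

Let $\fg$ be the Lie algebra of the Galois image, tensored with $\Qbar_\ell$. It acts semisimply, by the theorem of Zarhin and Mori. Its image in $\End(V_\sigma)$ contains a nonzero nilpotent element. Hence each $V_\sigma$ is an irreducible $\fg$-module.

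Near $t=\infty$, put $t=s^{-2r}$, $x=s^{-2}x_1$ and $y=s^{-r}y_1$. The curve acquires the smooth reduction $y_1^2=x_1^r+1$. A generator of tame inertia acts on it by $(x_1,y_1)\mapsto(\zeta'x_1,-y_1)$, with $\zeta'$ of order $r$. Its eigenvalues on $V_\ell A$ are thus $-\zeta_r^j$ for $1\leq j\leq r-1$, each occurring once. On $V_\sigma$ they are $-\zeta_r^{\pm j(\sigma)}$, where $j:\Sigma\to(\bZ/r\bZ)^\times/\{\pm1\}$ is a bijection.

Suppose that $V_\sigma$ and $V_\tau$ are isomorphic $\fg$-modules. By Schur's lemma, the two Galois representations differ by a character. The ratios $\zeta_r^{\pm2j(\sigma)}$ and $\zeta_r^{\pm2j(\tau)}$ of the inertia eigenvalues then agree, so $\sigma=\tau$. The commutant of $\fg$ therefore has dimension $g$. It contains $\End^0(A_{\overline K})\otimes\Qbar_\ell$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By Lemma \ref{example}, $A$ satisfies the hypotheses of Theorem \ref{main}. Let $d$ be odd, and let $w$ be a place of $\bF_{q_0}(t)$ of degree $d$ at which $J$ has good ordinary reduction. There is a unique place $v$ of $K$ above $w$, and it has degree $d$ over $\bF_q$.

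The algebra $\End^0(A_v)$ contains $F$ and the Frobenius endomorphism $\pi_w$ of $J_w$. For $a\in F$,
\[
\pi_w\,a=\iota^d(a)\,\pi_w=\iota(a)\,\pi_w ,
\]
so this algebra is not commutative. A simple ordinary abelian variety over a finite field has a commutative endomorphism algebra \cite[\S7]{Wat}. Hence $A_v$ is not simple. The number of places $w$ is $(1+o(1))\,q_0^d/d=(1+o(1))\,q^{d/2}/d$.
\end{proof}

\end{document}
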